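\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,fullpage,enumerate,graphicx}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Z}{\mathbb Z}
\newcommand{\lam}{\lambda}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}

\title{Harish-Chandra's regularity theorem for stably graded Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

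\begin{abstract}
Let $\fh=\bigoplus_{i\in\Z/m}\fh_i$ be a stably graded semisimple Lie algebra over a $p$-adic field. We prove that every invariant distribution on $\fh_1$ with compactly generated support has a locally integrable Fourier transform. We also prove that regular semisimple orbital integrals are dense among the invariant distributions. There is no restriction on the type of $\fh$, on $m$ or on $p$.

The analytic part of the argument applies to general representations of reductive groups in any characteristic. It gives local integrability for Fourier transforms of regular semisimple orbital integrals on reductive Lie algebras, including bad characteristic.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a non-Archimedean local field, with uniformizer $\varpi$ and residue field of size $q$. Let $\bG$ be a connected reductive $F$-group with Lie algebra $\fg$, and put $G=\bG(F)$. Let $V$ be an algebraic representation of $\bG$, and let $\chi:G\to\mathbb C^\times$ be a smooth character.

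Write $\cS(V)=C_c^\infty(V)$ and $(gf)(x)=f(g^{-1}x)$. A distribution $T$ on $V$ is \emph{equivariant} if $T(gf)=\chi(g)T(f)$ for all $g\in G$ and $f\in\cS(V)$. Its Fourier transform $\hat T$ is a distribution on $V^*$.

\subsection{Regular vectors and orbital integrals}
Let $\pi:V\to F^r$ be the map given by homogeneous generators, of positive degree, of the algebra of invariant polynomials.
\begin{itemize}
\item A vector is \emph{null} if it lies in $\cN:=\pi^{-1}(0)$.
\item A distribution $T$ is \emph{bounded} if $\pi(\operatorname{supp}T)$ is bounded. This holds whenever $T$ is supported in the closure of $G\cdot C$ for a compact set $C$.
\item A vector $x$ is \emph{transversal} if, over $\bar F$, the space $(\fg x)^\perp\subset V^*$ contains no non-zero null vector.
\item A vector is \emph{regular} if it is transversal and its $\bG$-orbit is Zariski closed.
\item Let $x$ be regular, and let $\mathbf A_x$ be a maximal split torus fixing $x$. If $\chi$ is trivial on $A_x$, set
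$$\mu_x(f)=\int_{G/A_x}f(gx)\chi(g)\,dg .$$
\end{itemize}

By a \emph{grading} we mean an action of the group scheme $\mu_m$ on a connected reductive group $\bH$, in characteristic $0$. It gives a decomposition $\fh=\bigoplus_{i\in\Z/m}\fh_i$. We attach to it the pair
$$\bG=(\bH^{\mu_m})^0,\qquad V=\fh_1\cap[\fh,\fh].$$
Following \cite{RLYG}, the grading is \emph{stable} if $\bH$ is semisimple and $V$ has a stable vector, that is, a vector with closed orbit and finite stabilizer. In that case the regular vectors are exactly the stable ones, see \S\ref{ssec:pfA}. Examples are $\mathrm{SL}_3$ acting on ternary cubics, $\mathrm{SL}_9$ on $\Lambda^3F^9$, and $\mathrm{SL}_5\times\mathrm{SL}_5$ on $F^5\otimes\Lambda^2F^5$.

\subsection{Main results}

\begin{introtheorem}[\S\ref{ssec:pfA}]\label{thm:main}
Let $\operatorname{char}F=0$, let $(\bG,V)$ come from a stable grading, and let $\chi$ be unitary. Then:
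\begin{enumerate}[(i)]
\item \textup{(Density)} If $f\in\cS(V)$ is annihilated by all the orbital integrals $\mu_x$ of regular vectors, then it is annihilated by every equivariant distribution.
\item \textup{(Regularity)} For every bounded equivariant distribution $T$ on $V$, the distribution $\hat T$ is given by a function in $L^1_{loc}(V^*)$.
\end{enumerate}
\end{introtheorem}

\begin{introtheorem}[\S\ref{ssec:pfB}]\label{thm:lie}
Let $F$ have any characteristic. If $\operatorname{char}F=2$, assume that all roots and coroots of $\bG$ have non-zero differential. Then the orbital integral of any regular semisimple element of $\fg$ or of $\fg^*$ has a locally integrable Fourier transform.
\end{introtheorem}

\begin{remark*}
In positive characteristic we treat only regular orbital integrals. We make no claim there about general bounded distributions.
\end{remark*}

\subsection{Background and motivation}
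For $V=\fg$ in characteristic $0$, density and regularity are theorems of Harish-Chandra \cite[Theorems 3.1 and 4.4]{HC99}. They underlie harmonic analysis on $p$-adic Lie algebras, and one would like to have them for Vinberg's graded Lie algebras \cite{Vin}.

Rader and Rallis extended Howe's finiteness theorem to the graded setting \cite[Theorem 6.1]{RR}. Regularity, however, can fail already for $m=2$. For example, let $\mathrm{SO}_4$ act on $2\times2$ matrices preserving the determinant. The invariant measure $\int_F\psi(t\det x)\,dt$, where $\psi$ is an additive character, lives on the null cone and is proportional to its own Fourier transform. For $m=2$ there are positive results for particular symmetric spaces, see for example \cite{Hak,Zha,Xue}. Over the reals, the corresponding questions for nice symmetric pairs go back to \cite{Sek}. Their $D$-module versions for polar representations and gradings are studied in \cite{BNS,VX}. We know of no earlier general $p$-adic regularity or density theorem for gradings of order $m\geq3$.

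Theorem \ref{thm:lie} was known in sufficiently large characteristic \cite{CGH}. For $\mathfrak{gl}_n$ in any characteristic, \cite[Theorem A$'$]{AGKS} bounds the Fourier transform of an elliptic orbital integral by an orbital integral times a logarithmic factor; see also \cite{AAGKS}. The treatment of nilpotent orbital integrals in \cite{Tsa} assumes, among other things, that the characteristic does not divide the order of the Weyl group.

\subsection{Idea of the proof}
Let $\lam$ be a cocharacter of $\bG$ and let $W$ be a representation. Denote by $\rho_W(\lam)$ the sum of the positive weights of $\lam$ on $W$, counted with multiplicity. Such functions appear in the temperedness criterion of Benoist and Kobayashi \cite{BK}. Define $e_\chi$ by $|\chi(\lam(\varpi))|=q^{-e_\chi(\lam)}$, and put
$$\kappa(\lam)=\rho_{V^*}(\lam)-\rho_\fg(\lam)+e_\chi(\lam).$$

\begin{definition}
The triple $(\bG,V,\chi)$ is \emph{balanced} if the following hold for every $F$-cocharacter $\lam$, including the trivial one:
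\begin{itemize}
\item $\kappa(\lam)\geq0$;
\item if $\kappa(\lam)=0$, then both fixed spaces $V^\lam$ and $(V^*)^\lam$ contain regular vectors.
\end{itemize}
\end{definition}

The main results follow from three statements. The first is analytic.

\begin{introtheorem}[\S\ref{sec:orb}]\label{thm:orb}
Let $F$ have any characteristic and let $(\bG,V,\chi)$ be balanced. Let $x$ be a regular vector such that $\chi|_{A_x}=1$. Then $\mu_x$ converges absolutely, and $\hat\mu_x\in L^1_{loc}(V^*)$.
\end{introtheorem}

To prove it, we reduce to the case where $\mathbf A_x$ is trivial and cut $\mu_x$ along the Cartan decomposition. On a fixed lattice, the Fourier transform of the piece indexed by $\lam$ has $L^1$-norm $O(q^{-\kappa(\lam)})$. This bound is not summable along directions where $\kappa$ vanishes. In those directions we use that the sum stabilizes at a transversal point after logarithmically many steps. The piece indexed by $\lam$ therefore lives on an exponentially small part of the relevant box. Stabilization of this kind is due to Harish-Chandra \cite{HC70}, and was made uniform in the torus for $\mathrm{GL}_n$ in \cite{AGKS}.

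The second statement passes from orbital integrals to all distributions.

\begin{introtheorem}[\S\ref{sec:dens}, \S\ref{sec:howe}]\label{thm:graded}
Let $\operatorname{char}F=0$, let $(\bG,V)$ come from a grading, and assume that $(\bG,V,\chi)$ is balanced. Then assertions (i) and (ii) of Theorem \ref{thm:main} hold.
\end{introtheorem}

The third statement concerns weights only. Its proof uses the classification of stable gradings.

\begin{introtheorem}[\S\ref{sec:ineq}]\label{thm:ineq}
For a stable grading, $\rho_V(\lam)>\rho_\fg(\lam)$ for every non-trivial cocharacter $\lam$ of $\bG_{\bar F}$.
\end{introtheorem}

\subsection{Comparison to the adjoint case}
The proof of Theorem \ref{thm:graded} follows the plan of \cite{HC99}: descent, homogeneity on the null cone, and Howe's finiteness theorem. Two points are different.

First, $\fh_1$ is usually not self-dual, and $G$ need not preserve its Haar measure. So we carry the character $\chi$ along, and we bound only the \emph{sum} of the degrees of homogeneity of a nilpotent orbit in $V$ and a nilpotent orbit in $V^*$ (Lemma \ref{lem:hom}). For $V=\fg$ this is the inequality $\dim O+\dim O^*<2\dim\fg$, which also drives \cite{Tsa}.

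Second, we use no Weyl integration formula and no pointwise bound on orbital integrals. This is why Theorem \ref{thm:orb} is insensitive to the characteristic.

\subsection{Structure of the paper}
Standard facts are collected in \S\ref{sec:conv}. In \S\ref{sec:van} we prove an effective non-stationary phase lemma, which is used in \S\ref{sec:orb} to obtain Theorems \ref{thm:orb} and \ref{thm:lie}. The two parts of Theorem \ref{thm:graded} are proved in \S\ref{sec:dens} and \S\ref{sec:howe}. Theorems \ref{thm:ineq} and \ref{thm:main} are proved in \S\ref{sec:ineq}.

\section{Conventions and notation}\label{sec:conv}

\subsection{Conventions}
\begin{enumerate}
\item Algebraic groups are written in bold and their groups of $F$-points in italics. Outside \S\ref{sec:ineq}, cocharacters are defined over $F$.
\item The letters $C,c,\varepsilon$ denote positive constants that may change from line to line. We write $t_+=\max(t,0)$.
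\item Fix a non-trivial additive character $\psi$ of $F$. For $\varphi\in\cS(V^*)$ put $\hat\varphi(x)=\int\varphi(\xi)\psi(\langle\xi,x\rangle)\,d\xi$, and put $\hat T(\varphi)=T(\hat\varphi)$.
\item If $T$ is $\chi$-equivariant, then $\hat T$ is $\chi^*$-equivariant for $\chi^*=\chi\,|\det_V|^{-1}$. We always use $\chi^*$ on $V^*$. Since $\rho_V-\rho_{V^*}$ is the sum of all weights of $V$, the triples $(\bG,V,\chi)$ and $(\bG,V^*,\chi^*)$ have the same function $\kappa$. So one is balanced if and only if the other is.
\end{enumerate}

\subsection{Notation and standard facts}\label{ssec:facts}
Let $\mathbf A$ be a maximal split torus of $\bG$, and let $\mathbf P_0\supset\mathbf A$ be a minimal parabolic subgroup. Let $K$ be the parahoric subgroup of a special vertex in the apartment of $\mathbf A$, with $\vol K=1$.
\begin{enumerate}[(F1)]
\item (\cite{Tit}) We have $G=KP_0$. There is a compact set $\Omega=K\Omega K$ such that the sets $\Omega\lam(\varpi)\Omega$, for $\lam\in X_*(\mathbf A)$, cover $G$. Their volumes are at most $Cq^{\rho_\fg(\lam)}$.
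\item There is a $K$-stable lattice in $V$ which is the sum of its intersections with the weight spaces of $\mathbf A$. Indeed, take a lattice stable under the parahoric group scheme, which contains the split model of $\mathbf A$.
\item (\cite{KT}) Given $n$ and $d$, there are $C,\theta>0$ with the following property. For every polynomial $Q\neq0$ of degree at most $d$, every lattice $B\subset F^n$ and every $\eta>0$,
$$\vol\{y\in B:|Q(y)|\leq\eta\sup\nolimits_B|Q|\}\leq C\eta^\theta\vol B.$$
\item (\cite[\S1.4]{Ber}) Suppose $f\in\cS(V)$ is annihilated by every equivariant distribution supported on a single fiber of $\pi$. Then it is annihilated by every equivariant distribution.
\item (\cite{Vin}) For a grading, $V$ is closed under Jordan decomposition. Its vectors with closed orbit are the semisimple ones, and its null vectors are the nilpotent ones. Each fiber of $\pi$ has finitely many geometric orbits, hence finitely many $G$-orbits. The Killing form identifies $V^*$ with $\fh_{-1}\cap[\fh,\fh]$, and $(\fg x)^\perp$ with the centralizer of $x$ in this space.
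\item For a grading, the graded Jacobson--Morozov theorem attaches to each $e\in\cN$ a cocharacter $\lam$ of $\bG$ with $\lam(t)e=t^2e$. By $\mathfrak{sl}_2$-theory, $\fg e$ contains all weight spaces of $\lam$ in $V$ of positive weight. For $e=0$ we take $\lam$ trivial.
\end{enumerate}

\section{Effective vanishing of averages}\label{sec:van}

The non-transversal vectors form a closed $\bG$-stable cone, because the projectivized null cone of $V^*$ is complete. Choose a finite-dimensional graded $\bG$-stable space $I\subset F[V]$ whose zero set is this cone, and a $K$-stable lattice $I_0\subset I$. Put
$$R(x)=\min\Big(1,\sup_{Q\in I_0}|Q(x)|\Big).$$
Then $R$ is $K$-invariant, and $R(gx)\leq CR(x)$ for $g$ in a given compact set. Define $I^*$, $R^*$ and $\pi^*$ in the same way for $V^*$.

For $V=\fg$, the qualitative form of the next lemma is well known; see Huntsinger's appendix to \cite{AD}.

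\begin{lemma}\label{lem:van}
For every $C_0$ there is $M$ with the following property. Let $x\in V$ be transversal with $|x|\leq C_0$. Let $\xi\in V^*$ satisfy $|\pi^*(\xi)|\leq C_0$ and $|\xi|\geq MR(x)^{-M}$. Then
$$\int_K\chi(k)\psi(\langle\xi,kx\rangle)\,dk=0 .$$
\end{lemma}

\begin{proof}
Let $\Phi(x,\xi)\in\fg^*$ be the functional $Y\mapsto\langle\xi,Yx\rangle$. Let $Q\in I$ and let $\xi_j$ be a coordinate on $V^*$. Then $Q(x)\xi_j$ vanishes wherever $\Phi(x,\xi)$ and $\pi^*(\xi)$ both vanish. By the Nullstellensatz, some power $(Q\xi_j)^N$ lies in the ideal generated by their components. We may take this identity homogeneous in $\xi$. For $|\xi|\geq1$ and $k\in K$ it gives
$$R(x)^N|\xi|^N\leq C\big(|\Phi(kx,\xi)|+1\big)|\xi|^{N-1}.$$
Put $\delta=R(x)^N/2C$. If $\delta|\xi|\geq1$, then $|\Phi(kx,\xi)|\geq\delta|\xi|$ for all $k\in K$.

Partition $K$, once and for all, into finitely many coordinate balls. We choose them so that on each ball $\chi$ and the Haar density are constant, and the matrix coefficients of $V$ are convergent power series. The phase $\langle\xi,kx\rangle$ then has gradient of size at least $c\delta|\xi|$, and all its Taylor coefficients have size at most $C|\xi|$.

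Subdivide into balls of radius comparable to $c'\delta$, with $c'$ small. On each of them the linear term strictly dominates the higher terms. By Hensel's lemma, the phase pushes the measure of such a ball to the uniform measure on a ball in $F$ of radius at least $c\delta^2|\xi|$. The integral of $\psi$ over that ball vanishes once $\delta^2|\xi|$ is large.
\end{proof}

\section{Regular orbital integrals - Proof of Theorems \ref{thm:orb} and \ref{thm:lie}}\label{sec:orb}

\subsection{The elliptic case}
Call $x\in V$ \emph{elliptic} if $\lim_{t\to0}\lam(t)x$ exists for no non-trivial cocharacter $\lam$.

\begin{prop}\label{prop:ell}
Assume that $\kappa\geq0$, and that $(V^*)^\lam$ contains a transversal vector whenever $\kappa(\lam)=0$. Let $x$ be elliptic and transversal. Then $\mu(f)=\int_Gf(gx)\chi(g)\,dg$ converges absolutely, and $\hat\mu\in L^1_{loc}(V^*)$.
\end{prop}

\begin{proof}
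By (F1), partition $G$ into bi-$K$-invariant sets $G_\lam\subset\Omega\lam(\varpi)\Omega$, indexed by $\lam\in X_*(\mathbf A)$. Put
$$\Theta_\lam(\xi)=\int_{G_\lam}\chi(g)\psi(\langle\xi,gx\rangle)\,dg,$$
and fix a lattice $B\subset V^*$.

\medskip\noindent\emph{Step 1. We have $|gx|\geq cq^{\varepsilon|\lam|}$ for $g\in G_\lam$.}

Let $y\in\Omega x$. Consider the $\lam\in X_*(\mathbf A)\otimes\mathbb R$ that are non-negative on every weight occurring in $y$. They form a rational polyhedral cone, which is zero because $y$ is elliptic. So every unit vector $\lam$ is negative on some weight occurring in $y$. The claim follows by compactness of $\Omega x$ and of the unit sphere.

Hence $\mu$ converges, and $\hat\mu=\sum_\lam\Theta_\lam$ as distributions. It remains to show that $\sum_\lam\|\Theta_\lam\|_{L^1(B)}$ is finite.

\medskip\noindent\emph{Step 2. Reduction to a volume estimate.}

Let $\vartheta(\xi)=\int_K\chi(k)\psi(\langle\xi,kx\rangle)\,dk$. By Lemma \ref{lem:van}, there is a lattice $B'$ such that $\vartheta$ vanishes on $(G\cdot B)\smallsetminus B'$. Since $G_\lam$ is right $K$-invariant, for $\xi\in B$ we get
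$$|\Theta_\lam(\xi)|=\Big|\int_{G_\lam}\chi(g)\vartheta(g^{-1}\xi)\,dg\Big|\leq Cq^{-e_\chi(\lam)}\int_{G_\lam}1_{gB'}(\xi)\,dg .$$
Next use the left $K$-invariance of $G_\lam$, and apply Lemma \ref{lem:van} with $V$ and $V^*$ exchanged. Since $\pi(gx)=\pi(x)$, Step 1 shows that for $\xi\in B$,
$$\Theta_\lam(\xi)=0\quad\text{unless}\quad R^*(\xi)\leq Cq^{-\varepsilon|\lam|}.$$

Choose a lattice $B_1\supset\Omega^{-1}B\cup\Omega B'$ spanned by weight vectors. Put $B_\lam=B_1\cap\lam(\varpi)B_1$, so that $\vol B_\lam=Cq^{-\rho_{V^*}(\lam)}$. If $g=\omega\lam(\varpi)\omega'$ with $\omega,\omega'\in\Omega$, then $\omega^{-1}(B\cap gB')\subset B_\lam$. By Fubini's theorem and (F1),
\begin{equation}\label{eq:L1}
\|\Theta_\lam\|_{L^1(B)}\leq Cq^{-\kappa(\lam)}p_\lam,\qquad
p_\lam:=\frac{\vol\{\xi\in B_\lam:R^*(\xi)\leq Cq^{-\varepsilon|\lam|}\}}{\vol B_\lam}.
\end{equation}

\medskip\noindent\emph{Step 3. The bound \eqref{eq:L1} decays exponentially in $|\lam|$.}

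Cover $X_*(\mathbf A)\otimes\mathbb R$ by finitely many rational simplicial cones, on each of which all weights of $V^*$ and of $\fg$ have constant sign. Fix one cone, with integral generators $\lam_j$. The function $\kappa$ is linear on it. Let $J=\{j:\kappa(\lam_j)=0\}$.

By assumption there is a transversal $\xi_0\in B_1$ fixed by $\sum_{j\in J}\lam_j$. Since the signs are constant, $\xi_0$ is fixed by each $\lam_j$ with $j\in J$. For $\lam=\sum t_j\lam_j$ in the cone, we have $t_j\leq C\kappa(\lam)$ for all $j\notin J$. Therefore $\varpi^k\xi_0\in B_\lam$ for some $0\leq k\leq C\kappa(\lam)+1$.

Choose a homogeneous $Q\in I^*$ with $Q(\xi_0)\neq0$. Then $\sup_{B_\lam}|Q|\geq cq^{-C_1\kappa(\lam)}$ for some $C_1>0$, and (F3) gives
$$p_\lam\leq\min\big(1,\;Cq^{-\theta(\varepsilon|\lam|-C_1\kappa(\lam))}\big).$$
If $\kappa(\lam)\geq\varepsilon|\lam|/2C_1$, then $q^{-\kappa(\lam)}$ is exponentially small. Otherwise $p_\lam$ is.
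\end{proof}

\subsection{Parabolic descent}
For a cocharacter $\lam$, let $V_{>0}$ be the sum of its positive weight spaces in $V$. Let $\mathbf U_\lam$ be the unipotent radical of its parabolic subgroup.

\begin{lemma}\label{lem:fix}
Let $y$ be a transversal vector fixed by a cocharacter $\lam$.
\begin{enumerate}[(i)]
\item The map $\fg\to V$, $Y\mapsto Yy$, is onto in every non-zero weight.
\item If $\kappa\geq0$, then this map is bijective in every non-zero weight and $\kappa(\pm\lam)=0$. Moreover, $u\mapsto uy$ is an isomorphism of varieties $\mathbf U_\lam\to y+V_{>0}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The space $(\fg y)^\perp$ is $\lam$-stable, and vectors of non-zero weight are null. This gives (i), and hence $\rho_V(\pm\lam)\leq\rho_\fg(\lam)$. On the other hand,
$$\kappa(\lam)+\kappa(-\lam)=\rho_V(\lam)+\rho_V(-\lam)-2\rho_\fg(\lam).$$
So $\kappa\geq0$ forces bijectivity and $\kappa(\pm\lam)=0$. The map $u\mapsto uy$ is equivariant for contracting actions of $\mathbb G_m$, and it is an isomorphism on the tangent spaces at the fixed points. By the graded Nakayama lemma it is an isomorphism.
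\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orb}]
Let $\mathbf L$ be the centralizer of $\mathbf A_x$, and let $V_0$ be the fixed space of $\mathbf A_x$. Choose $\lam_0\in X_*(\mathbf A_x)$ with the same centralizer and fixed space. Put $\mathbf U=\mathbf U_{\lam_0}$. Let $V_+$ and $(V^*)_+$ be the positive parts for $\lam_0$.

\medskip\noindent\emph{Step 1. The vector $x\in V_0$ is elliptic for $\mathbf L/\mathbf A_x$.}

Let $\lam$ be a cocharacter of $\mathbf L$ for which $y=\lim_{t\to0}\lam(t)x$ exists. The orbit of $x$ is closed, so it contains $y$, and $y$ is transversal. By Lemma \ref{lem:fix}, $x=uy$ for a unique $u\in U_\lam$. The torus $\mathbf A_x$ fixes $x$ and $y$, so uniqueness gives $u\in L$. Now $u\lam u^{-1}$ fixes $x$ and commutes with $\mathbf A_x$. By maximality it takes values in $\mathbf A_x$, and hence so does $\lam$.

\medskip\noindent\emph{Step 2. Descent of the integral.}

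By Lemma \ref{lem:fix}, for $l\in L$ the map $u\mapsto ulx$ identifies $U$ with $lx+V_+$. Its Jacobian is a fixed constant times $\det(l|V_+)\det(l|\fu)^{-1}$. Put
$$\chi_L(l)=\chi(l)\,|\det(l|V_+)|^{-1}\,|\det(l|\fu)|.$$
This is a character of $L/A_x$. Let $\mu^L$ be the corresponding orbital integral of $x$ on $V_0$. The decomposition $G=KUL$ gives
\begin{equation}\label{eq:desc}
\mu_x(f)=c\int_K\chi(k)\,\mu^L\Big(y\mapsto\int_{V_+}f(k(y+v))\,dv\Big)\,dk.
\end{equation}

\medskip\noindent\emph{Step 3. Proposition \ref{prop:ell} applies to $(\mathbf L/\mathbf A_x,V_0,\chi_L)$.}

Let $\kappa_L$ be the function attached to this triple, and let $\lam$ be a cocharacter of $\mathbf L$. For large $N$, separating the weights according to their sign on $\lam_0$ gives
$$\kappa(\lam-N\lam_0)=\kappa_L(\lam)+N\kappa(-\lam_0)=\kappa_L(\lam),\qquad (V^*)^{\lam-N\lam_0}=(V_0^*)^\lam .$$
Vectors of $V_0$ or $V_0^*$ that are null for $\mathbf L$ are null for $\bG$. Therefore those that are transversal for $\bG$ are transversal for $\mathbf L$. This verifies the hypotheses. Hence \eqref{eq:desc} converges absolutely, and $\widehat{\mu^L}$ is given by some $\Theta\in L^1_{loc}(V_0^*)$.

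\medskip\noindent\emph{Step 4. Conclusion.}

By \eqref{eq:desc} and Fourier inversion along $V_+$,
$$\hat\mu_x(\varphi)=c\int_K\int_{V_0^*}\int_{(V^*)_+}\chi(k)\,\Theta(\xi_0)\,\varphi(k(\xi_0+\xi_+))\,d\xi_+\,d\xi_0\,dk .$$
Put $W=V_0^*\oplus(V^*)_+$. The formula presents $\hat\mu_x$ as the push-forward of a locally integrable density under the proper map $K\times W\to V^*$. This map is submersive at $(k,\xi)$ when $\fg\xi+W=V^*$, which is a Zariski open condition on $\xi\in W$.

Since $\kappa(\lam_0)=0$, the space $V_0^*$ contains a transversal vector. That vector satisfies the condition, by Lemma \ref{lem:fix}(i). So the map is submersive outside a set of measure zero, and $\hat\mu_x$ is an absolutely continuous Radon measure.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lie}}\label{ssec:pfB}
Let $\mathbf T$ be a maximal $F$-torus, and identify $\ft^*$ with $(\fg^*)^{\mathbf T}$. An element $x\in\ft$ is regular semisimple if $d\alpha(x)\neq0$ for all roots $\alpha$. An element $\xi\in\ft^*$ is regular semisimple if $\xi(d\alpha^\vee(1))\neq0$ for all $\alpha$. By our assumption, both kinds of elements exist for every $\mathbf T$. For them we have $(\fg x)^\perp=\ft^*$ and $(\fg\xi)^\perp=\ft$.

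Every $\mathbf T$-fixed vector has a closed orbit. Indeed, its orbit under a Borel subgroup containing $\mathbf T$ is an orbit of a unipotent group, hence closed, and the flag variety is complete. In particular, a non-zero $\mathbf T$-fixed vector is not null. So regular semisimple elements are regular.

For $\chi=1$ we have $\kappa=0$, and every cocharacter lies in some $\mathbf T$. Thus $(\bG,\fg,1)$ and $(\bG,\fg^*,1)$ are balanced, and Theorem \ref{thm:orb} applies. \qed

\section{Density - Proof of Theorem \ref{thm:graded}(i)}\label{sec:dens}

In this section and the next, $\operatorname{char}F=0$ and $(\bG,V,\chi)$ is a balanced triple that comes from a grading.

Let $\cS(V)_\chi$ be the quotient of $\cS(V)$ by the span of all $gf-\chi(g)f$. Its dual is the space of equivariant distributions. The $G$-orbit of a regular vector $x$ is closed and has unimodular stabilizer. So it carries a non-zero equivariant distribution only if $\chi|_{G_x}=1$, and then every such distribution is a multiple of $\mu_x$.

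Let $\cR(V)\subset\cS(V)_\chi$ be the common kernel of the $\mu_x$. We have to prove that $\cR(V)=0$.

\subsection{Fourier transform}

\begin{lemma}\label{lem:open}
The regular vectors form a Zariski open set. It contains the set $\{\Delta\neq0\}$ for some non-zero invariant polynomial $\Delta$.
\end{lemma}

\begin{proof}
Work over $\bar F$, and let $x$ be regular. Its stabilizer is reductive. By transversality, every torus in the stabilizer acts trivially on $V/\fg x$, and hence so does the identity component. By Luna's slice theorem \cite{Lun}, all orbits near $x$ are closed. Transversality is open as well, so the regular set is open. Its complement is closed, invariant and disjoint from the closed orbit of $x$. An invariant polynomial therefore separates the two.
\end{proof}

\begin{lemma}\label{lem:FT}
The Fourier transform induces an isomorphism $\cR(V)\cong\cR(V^*)$.
\end{lemma}

\begin{proof}
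It induces an isomorphism $\cS(V)_\chi\cong\cS(V^*)_{\chi^*}$. Let $f$ represent a class in $\cR(V)$, and let $\mu_\xi$ be a regular orbital integral on $V^*$. By Theorem \ref{thm:orb} for $V^*$, we have $\mu_\xi(\hat f)=\int\Theta f\,dx$, where $\Theta\in L^1_{loc}(V)$ and $\Theta\,dx$ is equivariant.

A fiber of $\pi$ on which $\Delta\neq0$ is a finite union of closed regular orbits. So by (F4), the function $f\cdot1_{\{|\Delta|\geq\delta\}}$ has zero class for each $\delta>0$. Letting $\delta\to0$ and using dominated convergence, we get $\mu_\xi(\hat f)=0$. The opposite inclusion is symmetric.
\end{proof}

\subsection{Descent}

\begin{lemma}\label{lem:descent}
Assume that $\cR(V')=0$ for all balanced triples coming from gradings with $\dim V'<\dim V$. Then restriction embeds $\cR(V)$ into $\cS(\cN)_\chi$.
\end{lemma}

\begin{proof}
Let $s\in V$ be semisimple and non-zero. Its centralizer $\fh^s$ is graded. The corresponding pair is $\bG'=\bG_s^0$ and $V'=\fh_1\cap[\fh^s,\fh^s]$. Put $V_s=V\cap\fh^s$. Then $V=\fg s\oplus V_s$ and $V_s=Z\oplus V'$, where $Z$ is central in $\fh^s$ and contains $s$. In particular $\dim V'<\dim V$.

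\medskip\noindent\emph{Step 1. The triple $(\bG',V',\chi)$ is balanced.}

The $\bG'$-module $\fg s\cong\fg/\fg'$ is self-dual and $Z$ is trivial. So the function $\kappa$ of the new triple is the restriction of the old one.

Let $\lam$ be a cocharacter of $\bG'$ with $\kappa(\lam)=0$. The map $\bG^\lam\times V_s^\lam\to V^\lam$, $(g,y)\mapsto g(s+y)$, is submersive at $(1,0)$. By Lemma \ref{lem:open}, $s+y$ is regular for generic $y\in V_s^\lam$. Such a $y$ is semisimple. Any nilpotent element of $(V')^*$ that commutes with $y$ also commutes with $s+y$, so it is zero. Hence the $V'$-component of $y$ is regular.

Over $\bar F$, the module $(V')^*$ is the twist of $V'$ by a Chevalley involution that inverts $\lam$. So $((V')^*)^\lam$ also contains regular vectors. By openness, some of them are $F$-rational.

\medskip\noindent\emph{Step 2. Vanishing near the orbit of $s$.}

We use the analytic form of Luna's slice theorem (\cite{Lun}, \cite[\S2.3]{AG}). Let $Y\subset V_s$ be the preimage of a small compact open neighborhood of $0$ in $(V_s/\!/\bG_s)(F)$. Then $(g,y)\mapsto g(s+y)$ identifies $G\times_{G_s}Y$ with an open and closed subset $X_s\subset V$. We may also assume that $\operatorname{ad}(s+y)$ is invertible on $\fh/\fh^s$ for all $y\in Y$. Then $\fh^{s+y}=\fh^s\cap\fh^y$. Thus $s+y$ is regular whenever the $V'$-component of $y$ is regular.

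Frobenius descent identifies $\cS(X_s)_\chi$ with the $(G_s,\chi)$-coinvariants of $\cS(Y)$, compatibly with supports of distributions. By averaging over the finite group $G_s/G'$, we regard the latter space as a direct summand of $\cS(Z)\otimes\cS(V')_\chi$.

Let $f$ represent a class in $\cR(V)$, and let $f_s$ be the image of $f\cdot1_{X_s}$ in this summand. A regular orbital integral for $G'$ on $Y$ takes the same value on $f_s$ as its average over $G_s/G'$. This average corresponds to an equivariant distribution on a regular orbit in $V$, so the value is zero. Therefore $f_s\in\cS(Z)\otimes\cR(V')$, which is zero by Step 1. Thus $f$ is annihilated by every equivariant distribution supported in $X_s$.

\medskip\noindent\emph{Step 3. Conclusion.}

By (F6) applied to $V'$, the set $X_s$ contains every vector with semisimple part $s$. Hence each fiber of $\pi$ other than $\cN$ is covered by finitely many of the invariant open and closed sets $X_s$. So all equivariant distributions on that fiber annihilate $f$. The lemma now follows from (F4).
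\end{proof}

\subsection{Homogeneity}
Define $(Df)(x)=f(\varpi^{-2}x)$, both on $V$ and on $V^*$. By (F6), nilpotent orbits are stable under multiplication by $\varpi^2$. For such an orbit $O$, the space $\cS(O)_\chi$ has dimension at most one. When it is non-zero, write $q^{-d(O)}$ for the absolute value of the eigenvalue of $D$ on it.

\begin{lemma}\label{lem:hom}
Suppose that $\bG$ acts non-trivially on $V$. Let $O\subset V$ and $O^*\subset V^*$ be nilpotent orbits that carry non-zero equivariant distributions. Then
$$d(O)+d(O^*)<2\dim V.$$
\end{lemma}

\begin{proof}
Choose $e\in O$ and $e^*\in O^*$ whose cocharacters $\lam$ and $\lam^*$ from (F6) are dominant elements of $X_*(\mathbf A)$. Fix a basis of $V$ consisting of weight vectors. Let $w$ and $w^*$ denote the weights of $\lam$ and $\lam^*$ on a basis vector. Sums over $V$ below run over this basis.

An equivariant distribution on $O$ is a smooth nowhere vanishing measure. The map $\varpi^2\lam(\varpi)^{-1}$ preserves $O$ and fixes $e$. Computing its Jacobian at $e$ gives
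$$d(O)=e_\chi(\lam)+\sum_{j}(2-j)\dim(\fg e)_j,$$
where the subscript is the weight of $\lam$. The space $(\fg e)_j$ is a quotient of $\fg_{j-2}$, and it equals $V_j$ for $j>0$. Therefore
$$d(O)\leq e_\chi(\lam)+\rho_\fg(\lam)-\sum_V(w-2)_+ .$$
The same bound for $(V^*,\chi^*)$ reads
$$d(O^*)\leq e_\chi(\lam^*)+\rho_\fg(\lam^*)-\sum_V\big(w^*+(-w^*-2)_+\big).$$
Note that $w^*+(-w^*-2)_+=(w^*+2)_+-2$. Since $\rho_\fg$ is additive on dominant cocharacters,
$$\kappa(-\lam-\lam^*)=\sum_V(w+w^*)_+-\rho_\fg(\lam)-\rho_\fg(\lam^*)-e_\chi(\lam)-e_\chi(\lam^*).$$
Adding the two bounds, we obtain
$$d(O)+d(O^*)\leq2\dim V-\kappa(-\lam-\lam^*)-\sum_V\big[(w-2)_++(w^*+2)_+-(w+w^*)_+\big].$$
Each subtracted term is non-negative.

Suppose that all of them vanish. Then $w=2$ whenever $w+w^*=0$, so $V^{\lam+\lam^*}$ consists of null vectors. Since $\kappa(-\lam-\lam^*)=0$, this space contains a regular vector, which must be $0$. But if $0$ is transversal, then $V^*$ has no non-zero null vectors over $\bar F$, and $\bG$ acts trivially. This is a contradiction.
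\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graded}(i)]
We use induction on $\dim V$. If $\bG$ acts trivially, then every vector is regular and there is nothing to prove. So assume that the action is non-trivial.

By Lemma \ref{lem:descent}, $\cR(V)$ is a $D$-stable subspace of $\cS(\cN)_\chi$. The latter space has a finite $D$-stable filtration whose graded pieces are quotients of the spaces $\cS(O)_\chi$. So $\cR(V)$ is finite-dimensional, and each eigenvalue of $D$ on it has absolute value $q^{-d(O)}$ for some $O$. The same holds for $\cR(V^*)$, since $V^*$ comes from the opposite grading.

We have $\widehat{Df}=q^{-2\dim V}D^{-1}\hat f$. If $\cR(V)\neq0$, then Lemma \ref{lem:FT} yields orbits with $d(O)+d(O^*)=2\dim V$. This contradicts Lemma \ref{lem:hom}.
\end{proof}

\section{Finiteness - Proof of Theorem \ref{thm:graded}(ii)}\label{sec:howe}

Let $J(C_0)$ be the space of equivariant distributions supported in $\{|\pi|\leq C_0\}$. The next lemma is Howe's finiteness theorem \cite{How} for gradings; cf.\ \cite[Theorem 6.1]{RR}. We recall the argument in order to allow for $\chi$.

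\begin{lemma}\label{lem:howe}
For every lattice $\Lambda\subset V$, the restrictions of the elements of $J(C_0)$ to $\cS(V/\Lambda)$ form a finite-dimensional space.
\end{lemma}

\begin{proof}
After shrinking $\Lambda$, we may assume that it is as in (F2). Let $|\cdot|$ be the norm whose unit ball is $\Lambda$. It is enough to prove the following: for $|x|$ large, $T(1_{x+\Lambda})$ is a linear combination of values $T(1_{x'+\Lambda})$ with $|x'|<|x|$, whose coefficients do not depend on $T\in J(C_0)$.

We may assume that $x+\Lambda$ meets $\{|\pi|\leq C_0\}$. Write $x=ty$ with $t\in F$ and $|y|=1$. For large $|t|$, the vector $y$ is close to the compact set $\{e\in\cN:|e|=1\}$. So it suffices to treat $y$ in a small neighborhood of one such $e$.

By (F6) and $G=KP_0$, there are $k\in K$ and a dominant $\lam\in X_*(\mathbf A)$ such that $e\in kV_{>0}\subset\fg e$. Put $a=k\lam(\varpi)k^{-1}$. Then $|ae|<1$ and
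$$\Lambda\subset a\Lambda+kV_{>0}\subset a\Lambda+\fg\cdot ae.$$
Choose a lattice $\mathfrak m\subset\fg$ such that $\Lambda':=a\Lambda+\mathfrak m\cdot ae$ contains $\Lambda$.

Let $|t|$ be large and let $y$ be close to $e$. For every $Y\in\mathfrak m$, the element $\exp(t^{-1}Y)$ lies in $\ker\chi$, preserves $a\Lambda$, and sends $ax$ into $ax+Y\cdot ae+a\Lambda$. So $T$ takes the same value on all cosets of $a\Lambda$ in $ax+\Lambda'$. Hence
$$T(1_{x+\Lambda})=\chi(a)^{-1}[\Lambda':a\Lambda]^{-1}\,T(1_{ax+\Lambda'}).$$
Finally, $ax+\Lambda'$ is a finite union of cosets of $\Lambda$, all of norm smaller than $|x|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:graded}(ii)]
Let $T\in J(C_0)$. Let $B\subset V^*$ be a lattice, and let $\Lambda\subset V$ be its annihilator with respect to $\psi$.

Suppose $f\in\cS(V/\Lambda)$ is annihilated by all $\mu_x$ with $|\pi(x)|\leq C_0$. Then $f\cdot1_{\{|\pi|\leq C_0\}}$ is annihilated by all $\mu_x$, so $T(f)=0$ by part (i). By Lemma \ref{lem:howe} and linear algebra, $T$ therefore agrees on $\cS(V/\Lambda)$ with a finite sum $\sum c_i\mu_{x_i}$. Hence $\hat T=\sum c_i\hat\mu_{x_i}$ on $B$. The right-hand side is integrable on $B$ by Theorem \ref{thm:orb}.
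\end{proof}

\section{The weight inequality - Proof of Theorems \ref{thm:ineq} and \ref{thm:main}}\label{sec:ineq}

To prove Theorem \ref{thm:ineq} we work over $\bar F$. Up to isogeny, $(\bG,V)$ is a product of pairs coming from stable gradings of simple Lie algebras, one for each orbit of simple factors of $\fh$. So we may assume that $\fh$ is simple. Such gradings are classified in \cite{RLYG}.

A stable vector has no limit under a non-trivial cocharacter, so $\rho_V(\lam)>0$ for all $\lam\neq0$. This proves the theorem for central $\lam$. In particular it settles the Coxeter and twisted Coxeter gradings, where $\bG$ is a torus.

\subsection{Classical types}
In the classical types (excluding ${}^3D_4$), the remaining stable gradings have the following form, up to isogeny and trivial summands of $V$.
\begin{itemize}
\item There is a cycle with vertices $i\in\Z/d$ and edges $(i,i+1)$, together with a reflection $\iota$ of this cycle.
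\item Each vertex carries a space $W_i$ of dimension $n_i$, and $W_{\iota(i)}=W_i^*$. At a fixed vertex, $W_i$ is a quadratic space.
\item There is an integer $n$ such that $n_i\in\{n,n+1\}$ at the fixed vertices and $n_i=n$ elsewhere.
\item The algebra $\fg$ has a summand $\operatorname{End}W_i$ for each pair of exchanged vertices, and a summand $\Lambda^2W_i$ for each fixed vertex.
\item The space $V$ has a summand $\Hom(W_i,W_{i+1})$ for each pair of exchanged edges, and a summand $S^2W_{i+1}$ for each fixed edge.
\end{itemize}

Let $N_i(u)$ be the number of weights of $\lam$ on $W_i$ that exceed $u$. Then
$$\rho_{\Hom(W_i,W_j)}=\int_{\mathbb R}N_j(n_i-N_i)\,du,\qquad \rho_{W_i}=\int_0^\infty N_i\,du .$$
Also $\rho_{S^2W}=\frac12\rho_{W\otimes W}+\rho_W$ and $\rho_{\Lambda^2W}=\frac12\rho_{W\otimes W}-\rho_W$.

Put $\delta_i=N_{i+1}-N_i$. We have
$$\sum_i\delta_i(n_i-N_i)=\tfrac12\sum_i\delta_i^2+\sum_i(n_i-n)\delta_i .$$
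This function of $u$ is even almost everywhere, because $N_{\iota(i)}(-u)=n_i-N_i(u)$ for almost all $u$. Consequently
$$\rho_V(\lam)-\rho_\fg(\lam)=\int_0^\infty\Big[\tfrac12\sum_i\delta_i^2+\sum_{(i,i+1)\text{ fixed}}N_{i+1}+\sum_{i\text{ fixed}}\big(N_i+(n_i-n)\delta_i\big)\Big]\,du .$$
Each term of the last sum equals $N_i$ or $N_{i+1}$, so the integrand is non-negative. The reflection fixes at least one vertex or edge, so the integrand vanishes only when all $N_i(u)$ vanish. For $\lam\neq0$ this does not happen for small $u>0$. Hence the integral is positive.

\subsection{Exceptional types}
Thirty gradings remain. Their Kac coordinates, listed in \cite{RLYG}, are all $0$ or $1$. The nodes with coordinate $0$ form the Dynkin diagram of $\bG$. Each node $i$ with coordinate $1$ gives an irreducible summand $V_i$ of $V$. Let $b_i$ be the label of this node in the affine diagram, and let $z_i$ be the character by which the connected center of $\bG$ acts on $V_i$. Then $\sum b_iz_i=0$.

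Let $2\rho$ be the sum of the positive roots of $\bG$. In each case we exhibit a combination $\sigma=\sum c_\beta\beta$ of the weights of $V$, with $0\leq c_\beta\leq1$, such that
\begin{equation}\label{eq:cert}
\sigma-2\rho\ \text{ is a combination of the simple roots with all coefficients positive.}
\end{equation}
For dominant non-central $\lam$ this gives
$$\rho_V(\lam)\geq\langle\sigma,\lam\rangle>\langle2\rho,\lam\rangle=\rho_\fg(\lam).$$
Both $\rho_V$ and $\rho_\fg$ are invariant under conjugation, so this proves the theorem.

\subsubsection*{Notation for the tables}
The letters $A,B,C,D$ denote standard representations of factors $\mathrm{SL}_2$, with weights $\pm1$. The symbols $U_k,U'_k,U''_k$ denote standard representations of factors $\mathrm{SL}_k$. Weights of $\mathrm{SL}_k$ are written in $\mathbb Q^k$ modulo $(1,\dots,1)$. Half-spin weights have an even number of minus signs.

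Bars separate the simple factors. The $\mathrm{SL}_2$ factors come first, in alphabetical order, and the others follow in order of appearance. A vector $\ell$ is paired with weights by the dot product.

\subsubsection*{The cases with $\bG$ semisimple}
Here $\sigma$ is the sum of all weights on which $\ell$ is strictly positive.

\medskip
\noindent\resizebox{\textwidth}{!}{$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|l|l|l}
\fh&m&V&\ell&\sigma\\\hline
G_2&2&A\otimes S^3B&(3\,|\,1)&(3\,|\,3)\\
{}^3D_4&3&S^3U_3&(1,0,-1)&(8,3,1)\\
F_4&3&U_3\otimes S^2U_3'&(2,0,-2\,|\,1,0,-1)&(5,2,0\,|\,7,5,2)\\
F_4&2&A\otimes(\Lambda^3_0\text{ of }\mathrm{Sp}_6)&(1\,|\,3,2,1)&(3\,|\,8,4,3)\\
E_6&3&U_3\otimes U_3'\otimes U_3''&(1,0,-1)\text{ in each factor}&(6,3,1)\text{ in each factor}\\
{}^2E_6&4&A\otimes S^2U_4&(1\,|\,3,2,-2,-3)&(3\,|\,8,7,2,1)\\
{}^2E_6&2&\Lambda^4_0\text{ of }\mathrm{Sp}_8&(4,3,2,1)&(11,7,5,1)\\
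E_7&2&\Lambda^4U_8&(7,5,\dots,-7)&(24,21,19,16,15,12,10,7)\\
E_8&5&U_5\otimes\Lambda^2U_5'&(3,1,0,-1,-3\,|\,2,1,0,-1,-2)&(9,6,4,2,0\,|\,13,10,9,6,4)\\
E_8&4&U_4\otimes(\text{half-spin of }\mathrm{Spin}_{10})&(4,1,-1,-4\,|\,8,6,4,2,0)&(11,9,7,3\,|\,9,6,4,2,0)\\
E_8&3&\Lambda^3U_9&(4,3,\dots,-4)&(22,19,17,15,12,10,9,6,4)\\
E_8&2&\text{half-spin of }\mathrm{Spin}_{16}&(7,6,\dots,0)&(16,13,11,8,7,4,2,-1)
\end{array}$}

\subsubsection*{The other cases}
Superscripts in brackets are the labels $b_i$, with one entry for each copy of the summand. The symbol $1$ stands for a one-dimensional summand.

The table gives a number $\tau$ with $\tau b_i\leq\dim V_i$ for all $i$. In $V_i$ we distribute the total mass $\tau b_i$ as follows. Give coefficient $1$ to the weights in decreasing order of $\ell$. At the last level reached, share the remaining mass equally among the weights of that level. Since $\sum b_iz_i=0$, the resulting $\sigma$ vanishes on the connected center.

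\medskip
\noindent\resizebox{\textwidth}{!}{$
\renewcommand{\arraystretch}{1.4}
\begin{array}{c|c|l|c|l|l}
\fh&m&\text{summands of }V&\tau&\ell&\sigma\\\hline
G_2&3&1^{[1]},\ (S^3A)^{[2]}&\frac12&1&3\\
{}^3D_4&6&A^{[1]},\ (S^3A)^{[1]}&1&1&4\\
F_4&8&1^{[1,2]},\ A^{[2]},\ (S^2A)^{[3]}&\frac12&1&3\\
F_4&6&A^{[1]},\ B^{[2]},\ (A\otimes S^2B)^{[3]}&\frac23&(2\,|\,1)&(\frac83\,|\,\frac83)\\
F_4&4&A^{[1]},\ (A\otimes S^2U_3)^{[3]}&\frac53&(1\,|\,2,1,0)&(\frac{10}3\,|\,6,3,1)\\
E_6&9&1^{[1,1,1]},\ A^{[2,2,2]}&\frac12&1&3\\
E_6&6&A^{[1]},\ B^{[1]},\ C^{[1]},\ (A\otimes B\otimes C)^{[3]}&1&(1\,|\,1\,|\,1)&(\frac83\,|\,\frac83\,|\,\frac83)\\
{}^2E_6&12&1^{[1,1]},\ A^{[2]},\ (S^2A)^{[2]}&\frac12&1&3\\
{}^2E_6&6&(U_3^*)^{[1]},\ (A\otimes S^2U_3)^{[2]}&\frac52&(1\,|\,2,1,0)&(3\,|\,\frac{11}2,2,0)\\
E_7&14&1^{[1,1,2,2]},\ A^{[2,3,3]}&\frac13&1&\frac83\\
E_7&6&(U_3^*)^{[1]},\ (U_3'^{\,*})^{[1]},\ (A\otimes U_3\otimes U_3')^{[4]}&\frac94&(1\,|\,2,0,-2\,|\,2,0,-2)&(3\,|\,\frac{19}4,2,0\,|\,\frac{19}4,2,0)\\
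E_8&24&1^{[1,2,2,3,4]},\ A^{[3,4,5]}&\frac14&1&\frac52\\
E_8&20&1^{[1,2,2]},\ A^{[3,4]},\ B^{[3]},\ (A\otimes B)^{[5]}&\frac27&(1\,|\,2)&(\frac{16}7\,|\,\frac{16}7)\\
E_8&15&1^{[1]},\ A^{[2]},\ C^{[2]},\ (A\otimes B)^{[4]},\ (B\otimes C\otimes D)^{[6]}&\frac58&(3\,|\,2\,|\,2\,|\,3)&(\frac94\,|\,\frac94\,|\,\frac52\,|\,\frac94)\\
E_8&12&A^{[1]},\ B^{[2]},\ (A\otimes U_3^*)^{[3]},\ (B\otimes C\otimes U_3)^{[6]}&\frac{11}{12}&(5\,|\,4\,|\,4\,|\,12,8,0)&(\frac{13}6\,|\,\frac83\,|\,\frac52\,|\,3,1,-\frac54)\\
E_8&10&A^{[1]},\ (A\otimes U_3^*)^{[3]},\ (B\otimes U_3\otimes U_3')^{[6]}&\frac{13}{12}&(5\,|\,4\,|\,12,4,0\,|\,20,12,0)&(\frac{13}6\,|\,\frac52\,|\,\frac{13}4,1,-1\,|\,\frac92,2,0)\\
E_8&8&(A\otimes U_4^*)^{[2]},\ (B\otimes U_4\otimes U_3)^{[6]}&\frac{19}{10}&(11\,|\,4\,|\,24,20,8,0\,|\,20,8,0)&(\frac{11}5\,|\,3\,|\,5,\frac{16}5,\frac35,-\frac65\,|\,\frac{31}5,\frac{18}5,\frac85)\\
E_8&6&(U_4^*)^{[1]},\ (U_4\otimes\Lambda^2U_5)^{[5]}&4&(4,1,-1,-4\,|\,4,2,0,-2,-4)&(\frac{17}2,6,4,\frac32\,|\,\frac{25}2,10,8,6,\frac72)
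\end{array}$}

\medskip
Condition \eqref{eq:cert} is now read off factor by factor.
\begin{itemize}
\item For $\mathrm{SL}_2$, the entry must exceed $2$.
\item For $\mathrm{SL}_k$, subtract the mean of the entries. The $j$-th partial sum must then exceed $j(k-j)$ for $0<j<k$.
\item For $\mathrm{Sp}_{2k}$, all partial sums must exceed those of $(2k,\dots,4,2)$.
\item For $\mathrm{Spin}_{2k}$, all partial sums must exceed those of $(2k-2,\dots,2,0)$, for either sign of the last entry.
\end{itemize}
Every row satisfies these conditions. For example, take $E_8$ with $m=8$. The $\mathrm{SL}_4$ entry has partial sums $(3.1,\,4.4,\,3.1)$, to be compared with $(3,4,3)$. The $\mathrm{SL}_3$ entry has partial sums $(2.4,\,2.2)$, to be compared with $(2,2)$. This completes the proof of Theorem \ref{thm:ineq}. \qed

\subsection{Proof of Theorem \ref{thm:main}}\label{ssec:pfA}
Let $x$ be a stable vector. It is semisimple, and the graded reductive algebra $\fh^x$ vanishes in degree $0$. A finite order automorphism of a non-zero semisimple Lie algebra has non-zero fixed vectors, so $\fh^x$ is a Cartan subalgebra. It contains no non-zero nilpotent elements, and thus $x$ is regular.

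Conversely, let $x$ be regular. By Lemma \ref{lem:fix}(i) and Theorem \ref{thm:ineq}, its reductive stabilizer contains no non-trivial torus. So $x$ is stable.

Stable vectors form a non-empty open set in $V$, and also in $V^*$, by the Chevalley involution. Hence both spaces contain $F$-rational regular vectors. For unitary $\chi$ and $\lam\neq0$, Theorem \ref{thm:ineq} gives
$$\kappa(\lam)=\rho_V(-\lam)-\rho_\fg(-\lam)>0.$$
So $(\bG,V,\chi)$ is balanced, and Theorem \ref{thm:graded} applies. \qed

\end{document}
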